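\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\RP}{\mathbb{RP}}

\begin{document}

\title[Khovanov homology and surfaces in thickened 3-manifolds]{Khovanov homology and the genus of surfaces in thickened 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a closed oriented $3$-manifold. We show that a closed connected surface, smoothly embedded in $Y\times[0,1]$, can be traded for a connected surface embedded in $Y$ with the same Euler characteristic and the same mod $2$ homology class, provided that none of its one-sided curves is null-homologous mod $2$ in $Y$. For all such surfaces and all $Y$, this answers a question of Levine--Ruberman--Strle, who treated lens spaces using Heegaard Floer homology. We also prove that the Thurston norm with twisted integer coefficients gives a genus bound in $Y\times[0,1]$, although it fails to bound singular surfaces, and we extend our results to piecewise linear and immersed surfaces. The surface in $Y$ is found by a parity count among the terms of a Khovanov cobordism map, computed on the level surfaces of a Morse function. For surfaces with a null-homologous one-sided curve, the question remains open in general.
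\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A theorem of Gabai \cite{Gab} says that the Thurston norm of an integral homology class in a $3$-manifold $Y$ does not drop when singular surfaces are allowed. In particular, it does not drop for surfaces embedded in $Y\times I$, where $I=[0,1]$. With $\Z/2$ coefficients the first statement fails badly. For odd $k$, the covering $\RP^3\to L(2k,1)$ maps a projective plane onto the non-zero class, whereas an embedded surface in this class needs $k$ crosscaps by Bredon--Wood \cite{BW}. Whether the second statement survives is thus a problem about embeddings in dimension four, which homotopy theory cannot decide.

Throughout, $Y$ is closed, connected and oriented. The \emph{Euler genus} of a closed connected surface is $h(S)=2-\chi(S)$. For $\alpha\in H_2(Y;\Z/2)$, let $h_Y(\alpha)$ be the least Euler genus of a connected surface embedded in $Y$ that represents $\alpha$. Levine--Ruberman--Strle \cite{LRS} proved the following inequality for lens spaces and raised the possibility that it holds in general.

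\begin{question}\label{q:LRS}
Let $S\subset Y\times I$ be a closed, connected, smoothly embedded surface with normal Euler number $e(S)$. Is $h(S)-|e(S)|/2\geq h_Y([S])$?
\end{question}

Their proof uses Heegaard Floer correction terms, see also Ni--Wu \cite{NW}. The resulting bounds are invariants of homology cobordism, and $h_Y$ is not. For example, $2$-surgery on a slice knot is homology cobordant to $\RP^3$, but contains no projective plane if it is hyperbolic. The purpose of this article is to give an argument that works in every $3$-manifold.

\subsection{Flattening surfaces}
For $b\in H^1(Y;\Z/2)$, let $\Z^b$ be the local system of integers with monodromy $b$. A \emph{$b$-orientation} of a surface $S$ mapping to $Y$ is an isomorphism between its orientation local system and the pull-back of $\Z^b$. It exists if and only if $w_1(S)=b|_S$, and for closed $S$ it determines a class in $H_2(Y;\Z^b)$.

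We call $S$ \emph{twisted orientable} if it is $b$-orientable for some $b$. For connected $S$, this says exactly that no one-sided curve on $S$ is null-homologous mod $2$ in $Y$. Every surface embedded in $Y$ is twisted orientable, with $b$ its Poincar\'e dual, and the property is preserved by homotopy. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $S\subset Y\times I$ be a closed, connected, smoothly embedded, $b$-orientable surface. Then there is a closed, connected, $b$-orientable surface $R$ embedded in $Y$ with
\[
\chi(R)=\chi(S)\qquad\text{and}\qquad [R]=[S]\in H_2(Y;\Z/2).
\]
\end{theorem}

The Euler number of such an $S$ is the self-intersection number of its class in $H_2(Y\times I;\Z^b)$. This vanishes, because two copies of $S$ can be placed at different heights.

\begin{corollary}
Question~\ref{q:LRS} has a positive answer for every $Y$ and every twisted orientable $S$.
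\end{corollary}

The same argument controls the twisted integral class. Write $\chi_-(R)$ for the sum of $\max(0,-\chi)$ over the components of $R$.

\begin{theorem}\label{thm:norm}
Let $Y$ be irreducible and let $S\subset Y\times I$ be a closed, connected, smoothly embedded, $b$-oriented surface. Then its class in $H_2(Y;\Z^b)$ is represented by a $b$-oriented surface $R$ embedded in $Y$ with $\chi_-(R)\leq\chi_-(S)$.
\end{theorem}

For $b=0$ this is the consequence of Gabai's theorem mentioned above, obtained here without foliations. For $b\neq0$, the projective plane in $L(2k,1)$ shows that the corresponding statement about singular surfaces is false.

\subsection{Singularities}
The bound persists for certain singular surfaces. Note that the double points of a $b$-oriented immersed surface have well-defined signs.

\begin{theorem}\label{thm:sing}
Let $\alpha\in H_2(Y;\Z/2)$.
\begin{enumerate}
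\item Let $S$ be a closed, connected, $b$-oriented surface in the class $\alpha$, immersed in $Y\times I$ with $n_+$ positive and $n_-$ negative transverse double points. Then
\[
h_Y(\alpha)\leq h(S)+2\min(n_+,n_-).
\]
\item Let $B$ be a smooth $4$-ball in the interior of $Y\times I$. Let $S_1$ be a compact, connected, twisted orientable surface, properly and smoothly embedded in the exterior of $B$, with $\emptyset\neq\partial S_1\subset\partial B$. If $S_1$ represents $\alpha$ in $H_2(Y\times I,B;\Z/2)\cong H_2(Y;\Z/2)$, then
\[
h_Y(\alpha)\leq 1-\chi(S_1).
\]
\end{enumerate}
\end{theorem}

Part (2) implies $h(S)\geq h_Y([S])$ whenever $S\setminus B$ is smoothly embedded, connected and twisted orientable, and $\chi(S\cap B)\leq1$. This covers twisted orientable surfaces that are piecewise linearly embedded but not locally flat. It also covers surfaces whose failure to be twisted orientable is confined to such a ball.

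We do not answer Question~\ref{q:LRS} for arbitrary surfaces with a null-homologous one-sided curve. Remark~\ref{rem:limit} explains where the method stops.

\subsection{Khovanov homology on level surfaces}
The obvious way to flatten $S$ is to project it to $Y$ and to cut and paste along the double curves according to the $b$-orientation. This keeps the Euler characteristic under control, but it can split off many spheres, and discarding them ruins the estimate. One has to choose among many ways of cutting and pasting, and Khovanov homology makes this choice for us.

The idea comes from the work of Queffelec--Wedrich \cite{QW} on categorified skein modules, which builds on Bar-Natan \cite{BN} and Asaeda--Przytycki--Sikora \cite{APS}. For a surface $\Sigma$, they let Khovanov homology take values in a category of foams that remain \emph{embedded} in $\Sigma\times I$. The degree of a foam is governed by its Euler characteristic, and since undotted spheres vanish, the degree bounds its topological complexity. We apply this principle on all level surfaces of a Morse function on $Y$ at once. The map induced by $S$ then becomes a formal sum of closed surfaces embedded in $Y$, each with Euler characteristic $\chi(S)$. We work with Bar-Natan's cobordisms mod $2$, so as to keep the non-orientable terms that are discarded in degree zero in \cite{QW}. Extra components then cancel, and it remains to show that the sum is non-zero.

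This last step is a twisted version of the argument of Lee \cite{Lee} and Rasmussen \cite{Ras}, in the form given by Turner \cite{Tur} and Bar-Natan--Morrison \cite{BM}. Some other precursors should be mentioned. Asaeda--Frohman \cite{AF} studied formal sums of surfaces in a $3$-manifold modulo Bar-Natan's relations. Turaev--Turner \cite{TT} used unoriented TQFTs on surfaces. Dye--Kaestner--Kauffman \cite{DKK} applied Lee's theory to surfaces in thickened $3$-manifolds to bound the slice genus of virtual knots. Twisted orientations appear in Chen's work on links in $\RP^3$ \cite{Chen}.

\section{Projections and colorings}\label{sec:proj}

In this section and the next, $S$ is a closed connected $b$-orientable surface, smoothly immersed in $Y\times(0,1)$ with at worst transverse double points.

\subsection{Movies}
After a small perturbation, the projection $P\subset Y$ of $S$ is a generic surface, with double arcs, triple points and branch points. Choose a Morse function $f\colon Y\to\R$ that is generic with respect to $P$. In particular, its critical points lie off $P$. For all but finitely many $t$, the intersection $D_t$ of $P$ with the oriented level surface $f^{-1}(t)$ is a link diagram, whose crossing information comes from the $I$-coordinate.

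These diagrams form a movie that starts and ends with the empty diagram, see \cite{CS}. They change by isotopy, except for finitely many \emph{moves}:
\begin{itemize}
\item births, deaths and saddles,
\item Reidemeister moves,
\item one crossing change for each double point of $S$.
\end{itemize}
All our constructions take place near $P$, so the changes in the topology of the level surface have no effect on them.

Choose a small \emph{crossing disk} around each crossing of $D_t$. These disks sweep out tubes along the double arcs. Each Reidemeister move or crossing change takes place in a small ball $\Delta\times[t-\epsilon,t+\epsilon]$, where $\Delta$ is a disk in the level surface. We denote by $N$ the union of these tubes and balls, and set $P_0=P\setminus N$. Then $P_0$ is an embedded surface with finitely many components, which contains all births, deaths and saddles.

\begin{definition}
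A \emph{resolution} of $P$ is a closed surface $R$ embedded in $Y$ with $R\setminus N=P_0$.
\end{definition}

\begin{lemma}\label{lem:class}
Every resolution is homologous to $S$ mod $2$, and the map $H_2(Y;\Z^b)\to H_2(Y,N;\Z^b)$ is injective.
\end{lemma}
\begin{proof}
Since $N$ deformation retracts onto a graph, its second homology vanishes with any coefficients. For the first claim, note that $R+P$ is a mod $2$ cycle in $N$.
\end{proof}

\subsection{Colorings}
Let $Q$ be $P$ or one of its resolutions. Take two copies of $Y$ cut along $Q$, labeled $0$ and $1$, and glue them crosswise to obtain a double cover $L_Q\to Y$. Over a smooth point of $Q$, a point of $L_Q$ is the same as a co-orientation of $Q$: it singles out the side on which it lies in copy $0$. As $Y$ is oriented, this is also the same as an orientation of $Q$ at that point.

Let $L_b\to Y$ be the double cover of generators of $\Z^b$. We set $L=L_P\otimes L_b$, the fiber product modulo the diagonal deck transformation.

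\begin{definition}
A \emph{coloring} of a subset of $Y$ is a section of $L$ over it. A coloring of $P_0$, or of a diagram $D_t$ with its crossing disks removed, is \emph{admissible} if opposite ends have different colors at every crossing.
\end{definition}

Here and below, we compare colors within a disk or a ball by trivializing $L$ there. By construction, the colorings of $P_0$ are its $b$-orientations.

\begin{lemma}\label{lem:color}
Under this identification:
\begin{enumerate}
\item the admissible colorings of $P_0$ are the restrictions of the two $b$-orientations of $S$,
\item for every resolution $R$, the colorings of $R$ correspond bijectively to the $b$-orientations of $R$, compatibly with restriction to $P_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The part of $S$ over $N$ consists of a strip for each strand in each tube, and a disk for each strand in each ball. A path across a strip passes once through the other sheet of $P$, and there the copies $0$ and $1$ are exchanged. A continuous section of $L_P$ along this path thus gives opposite co-orientations at its two ends. Hence a $b$-orientation of $P_0$ extends over the strip precisely if the colors at the two ends differ. Once it extends over all strips, it is defined along the boundary circle of each disk, and so it extends over the disks as well.

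(2) The cycle $R+P$ bounds a mod $2$ chain in $N$. Exchanging the copies $0$ and $1$ over this chain gives an isomorphism $L_P\cong L_R$ that is the identity outside $N$. The sections of $L_R\otimes L_b$ over $R$ are the $b$-orientations of $R$.
\end{proof}

For an admissible coloring, the four ends of a crossing are colored in the cyclic pattern $(1,1,2,2)$. The coloring therefore extends over exactly one of the two smoothings, which we call \emph{admissible}. By the argument for (2), it is the oriented smoothing for the local orientation of $S$. Both admissible colorings of $P_0$ select the same smoothings.

\section{The Khovanov functor on level surfaces}\label{sec:Kh}

\subsection{Cobordisms and their degrees}
For a diagram $D$, we write $D_v$ for the multi-curve obtained from a choice $v$ of a $0$- or $1$-smoothing at each crossing. We set
\[
\omega(v)=\#\{\text{$0$-smoothings in }v\}-\#\{\text{$1$-smoothings in }v\}.
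\]
Bar-Natan's complex $[\![D]\!]$ is the direct sum of the $D_v$. Its differential is the sum of the saddles that change one $0$-smoothing into a $1$-smoothing. We work over $\F$, so there are no signs.

For tangles in a disk $\Delta$, morphisms are linear combinations of cobordisms embedded in $\Delta\times I$, modulo isotopy and three local relations. Spheres are zero, tori equal $2=0$, and the four-tube relation $Z_{12}+Z_{34}=Z_{13}+Z_{24}$ holds. Here $Z_{ij}$ is obtained from a cobordism with four marked disks by joining disks $i$ and $j$ with a tube.

\begin{theorem}[{\cite[Sections 4.3 and 6]{BN}}]\label{thm:BN}
If the tangle diagrams $D$ and $D'$ in $\Delta$ differ by a Reidemeister move, then there is a homotopy equivalence $[\![D]\!]\to[\![D']\!]$ whose matrix entries are sums of cobordisms $Z\colon D_v\to D'_{v'}$ that satisfy
\begin{equation}\label{eq:degree}
\chi(Z)=\omega(v)-\omega(v').
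\end{equation}
Here $\chi(Z)$ is computed after extending $Z$ by vertical sheets to a cobordism between closed multi-curves.
\end{theorem}

In \cite{BN} the tangles are oriented. If there are $c_\pm$ crossings of each sign, a choice $v$ with $r$ $1$-smoothings has homological degree $r-c_-$ and degree shift $r+c_+-2c_-$. The shift minus three times the homological degree equals $\omega(v)$. Since Bar-Natan's maps preserve both gradings, \eqref{eq:degree} follows by orienting the tangle arbitrarily.

We now assign a matrix of sums of embedded cobordisms to every move in the movie.
\begin{itemize}
\item A birth, death or saddle acts on each $D_v$ by that elementary cobordism.
\item A Reidemeister move acts by a fixed map from Theorem~\ref{thm:BN}, extended by vertical sheets outside $\Delta$.
\item A crossing change $D\to D'$ exchanges the names of the two smoothings at the crossing. If the admissible smoothing in $D$ is the $0$-smoothing, we use the map $\phi_0$ that is the identity cobordism on this smoothing and zero on the other.
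\item Otherwise we use the map $\phi_1$ that is zero on the $0$-smoothing of $D$. On the $1$-smoothing it is the sum of two cobordisms: the identity with a tube joining the two arcs in the crossing disk, and the identity with a trivial handle on one of these arcs.
\end{itemize}
Between moves, we carry each $D_v$ along by the isotopy. Multiplying out all these matrices, without applying any relations, gives a formal sum
\[
R_1+\dots+R_m
\]
of closed surfaces, possibly with repetitions. Each $R_i$ is stacked from embedded pieces lying at different heights of $f$, and it agrees with $P$ outside $N$. So each $R_i$ is a resolution of $P$.

\begin{lemma}\label{lem:chi}
If $n$ is the number of crossing changes at which $\phi_0$ is used, then $\chi(R_i)=\chi(S)-2n$ for all $i$.
\end{lemma}
\begin{proof}
Births, deaths and saddles preserve $\omega$, and their Euler characteristics add up to $\chi(S)$. The cobordisms for Reidemeister moves and for $\phi_1$ satisfy \eqref{eq:degree}. Those for $\phi_0$ satisfy $\chi(Z)=0=\omega(v)-\omega(v')-2$. The changes in $\omega$ add up to zero, since the movie starts and ends with the empty diagram.
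\end{proof}

\subsection{Counting colorings}
For a multi-curve $\gamma$ in a level surface, let $V(\gamma)$ be the $\F$-vector space with basis the colorings of $\gamma$. For a cobordism $Z$ from $\gamma$ to $\gamma'$, embedded in $Y$ and not necessarily orientable, let $V(Z)$ be the linear map whose matrix entries count the colorings of $Z$ with given boundary values. This assignment is compatible with composition.

\begin{lemma}\label{lem:relations}
The assignment $V$ respects Bar-Natan's local relations in every ball.
\end{lemma}
\begin{proof}
A sphere or a torus in a ball has two colorings, and so contributes the factor zero. For the four-tube relation, color the complement of the four disks, and let $\kappa_1,\dots,\kappa_4\in\F$ be the colors of their boundaries. The coloring extends uniquely over a disk, and it has $1+\kappa_i+\kappa_j$ extensions over a tube, counted mod $2$. Both sides of the relation thus give $\kappa_1+\kappa_2+\kappa_3+\kappa_4$.
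\end{proof}

We obtain a chain complex $C(D)=\bigoplus_vV(D_v)$ for every diagram in the movie.

\begin{lemma}\label{lem:homology}
The homology of $C(D)$ has a basis indexed by the admissible colorings of $D$. The moves induce chain maps, which act on these bases as follows.
\begin{enumerate}
\item For a birth, death or saddle, a matrix entry is $1$ if the two colorings extend over the elementary cobordism, and $0$ otherwise.
\item For a Reidemeister move in $\Delta$, an admissible coloring is sent to the unique admissible coloring that agrees with it outside $\Delta$.
\item The map $\phi_j$ preserves an admissible coloring if its admissible smoothing at the crossing is the $j$-smoothing of $D$, and sends it to zero otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
The differential is vertical outside the crossing disks. Hence $C(D)$ splits into summands indexed by the colorings of $D$ with these disks removed. Each summand is a tensor product, over the crossings, of complexes spanned by the smoothings over which the coloring extends.

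If the four ends of a crossing have the same color, its factor is the acyclic complex $\F\xrightarrow{1}\F$. If opposite ends have different colors, the factor is one-dimensional. In all other cases it is zero. This proves the first claim. Statement (1) is then immediate, because these moves take place away from the crossings.

For (2), we use Theorem~\ref{thm:BN} and Lemma~\ref{lem:relations}. The homotopy equivalence, its inverse and the homotopies are all vertical outside $\Delta$. They therefore respect the splitting according to the colors outside $\Delta$ and the crossing disks. Every strand in $\Delta$ meets $\partial\Delta$, and it passes through an even number of crossings more or fewer after the move. So a given outer coloring has at most one admissible extension, and it has one before the move if and only if it has one afterwards. The summands thus have homology of dimension at most one, and an isomorphism between one-dimensional $\F$-vector spaces is unique.

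For (3), the map $\phi_0$ is a projection onto a quotient complex followed by the inclusion of a subcomplex. The tube in $\phi_1$ acts as $1$ if the two arcs have the same color and as $0$ otherwise, while the handle acts as $1$. So $\phi_1$ is the projection onto the colorings in which the two arcs differ. Its composites with the saddle at this crossing vanish on either side, hence it is a chain map. The stated values follow.
\end{proof}

The next proposition is the key to all results in this article.

\begin{proposition}\label{prop:parity}
For every coloring $\kappa$ of $P_0$, the number
\[
\sum_{i=1}^m\#\{\text{colorings of $R_i$ that restrict to }\kappa\}
\]
is odd if $\kappa$ is admissible, and even otherwise.
\end{proposition}
\begin{proof}
In each component of $P_0$, choose a point that lies on a diagram $D_t$ away from the moves. At time $t$, insert the projection of $C(D_t)$ onto the span of the colorings that agree with $\kappa$ at this point. By the splitting in the previous proof, this is a chain map, which is diagonal in the basis of admissible colorings. Composing these projections with the maps for all moves gives an endomorphism of $C(\emptyset)=\F$. We compute it in two ways.

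On the chain level, it counts the colorings of the $R_i$ that agree with $\kappa$ at the chosen points. These are the colorings that agree with $\kappa$ on all of $P_0$, so we get the sum in question.

On homology, Lemma~\ref{lem:homology} shows that it counts sequences of admissible colorings of the successive diagrams, which match across the moves and agree with $\kappa$ at the chosen points. Such a sequence is an admissible coloring of $P_0$ equal to $\kappa$. There is one if $\kappa$ is admissible, and none otherwise. In the first case it is not killed at any crossing change, by our choice between $\phi_0$ and $\phi_1$.
\end{proof}

\section{Flattening}\label{sec:flat}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:sing}(1)]
Fix a point $x\in P_0$ and a color at $x$. Sum Proposition~\ref{prop:parity} over all colorings $\kappa$ of $P_0$ with this color at $x$. Exactly one of them is admissible, by Lemma~\ref{lem:color}(1). Hence
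\[
\sum_{i=1}^m\#\{\text{colorings of $R_i$ with the given color at }x\}
\]
is odd. By Lemma~\ref{lem:color}(2), the $i$th summand is zero unless $R_i$ is $b$-orientable. In that case it equals $2^{k-1}$, where $k$ is the number of components of $R_i$. It follows that some $R=R_i$ is connected and $b$-orientable. Lemmas~\ref{lem:class} and \ref{lem:chi} give $[R]=[S]$ and $\chi(R)=\chi(S)-2n$. If $S$ is embedded, then $n=0$, which proves Theorem~\ref{thm:main}.

The oriented smoothing of a crossing is its $0$-smoothing exactly when the crossing is positive. So $n$ counts the changes from a positive to a negative crossing, and these are the double points of one fixed sign. Reflecting $I$ exchanges the two signs without changing $h(S)$ or $[S]$. We can therefore arrange that $n=\min(n_+,n_-)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Let $\alpha\in H_2(Y;\Z^b)$ be the class of $S$. If $\alpha=0$, we take $R=\emptyset$.

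Suppose next that $2\alpha\neq0$. Every coloring of $P_0$ is a $b$-orientation, and so defines a class in $H_2(Y,N;\Z^b)$. Sum Proposition~\ref{prop:parity} over the colorings for which this class is the image of $\alpha$. The two $b$-orientations of $S$ have the distinct classes $\pm\alpha$, so by Lemma~\ref{lem:class} exactly one of these colorings is admissible. Hence some $R=R_i$ has an odd number of $b$-orientations with class $\alpha$.

No component of $R$ has a class that is killed by $2$, since reversing such a component would be a free involution on this set of orientations. As $Y$ is irreducible, every sphere in $Y$ is null-homologous. If $Y$ contains a projective plane, then $Y=\RP^3$ and all of $H_2(Y;\Z^b)$ is killed by $2$. So all components of $R$ have non-positive Euler characteristic, and
\[
\chi_-(R)=-\chi(R)=-\chi(S)\leq\chi_-(S).
\]

Finally, suppose that $\alpha$ has order $2$. By the Bockstein sequence, $\alpha$ is the image of the generator of $H_3(Y;\Z/2)$ in $H_2(Y;\Z^b)$. This image is represented by any embedded surface $Q$ that is Poincar\'e dual to $b$. Indeed, $\Z^b$ has a generator over $Y\setminus Q$ that changes sign across $Q$, and this defines a $3$-chain with boundary $2Q$. In particular, the mod $2$ class of $S$ is dual to $b$. The connected surface from Theorem~\ref{thm:main} is then dual to $b$ as well, and so it represents $\alpha$.
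\end{proof}

\begin{remark}
The surface $R$ agrees with $P$ outside $N$, which can be taken arbitrarily thin. So for any graph $\Gamma\subset Y$ in general position, we may also require that $R\cap\Gamma=P\cap\Gamma$. Moreover, the proof of Theorem~\ref{thm:main} uses $b$ only near $P$. To find a connected surface in $Y$ with the Euler characteristic and mod $2$ class of $S$, it is enough that $w_1(S)$ is pulled back from a neighborhood of one generic projection.
\end{remark}

\begin{remark}\label{rem:limit}
If $w_1(S)$ is not pulled back from a neighborhood of $P$, then no double cover of that neighborhood admits an admissible coloring, and all our counts are even. This already happens for a standard projective plane in a $4$-ball. The remaining case of Question~\ref{q:LRS} thus needs a different non-vanishing theorem.
\end{remark}

\section{Doubling and applications}\label{sec:double}

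We deduce the remaining results from Theorem~\ref{thm:main} by doubling. The double of a twisted orientable surface is twisted orientable, because we can pull back $b$ along the folding map.

\begin{proof}[Proof of Theorem~\ref{thm:sing}(2)]
After an ambient isotopy, $B=D^3\times[1/3,2/3]$ for a ball $D^3\subset Y$. For generic $y\in D^3$, the arc $\{y\}\times I$ misses $S_1$. The union of $B$ with a thin neighborhood of this arc is isotopic to $D^3\times I$. We may thus regard $S_1$ as properly embedded in $Y^\circ\times I$, where $Y^\circ=Y\setminus\operatorname{int}D^3$, with boundary in $\partial Y^\circ\times I$.

The double of $S_1$ is a closed connected surface in $(Y\#{-Y})\times I$. It has Euler genus $2-2\chi(S_1)$ and represents $(\alpha,\alpha)$. Theorem~\ref{thm:main} gives a connected surface in $Y\#{-Y}$ with the same Euler genus and class. Surger it along its circles of intersection with the separating sphere, innermost ones first. Each surgery raises $\chi$ by two and the number of components by at most one, so the sum of the Euler genera does not increase.

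We obtain a surface in each summand that represents $\alpha$. Joining its components by tubes preserves both the class and the total Euler genus. Hence $2h_Y(\alpha)\leq2-2\chi(S_1)$.
\end{proof}

For a piecewise linear surface, one takes $B$ to be a neighborhood of an arc in the surface through its singular points. The surface then meets $B$ in a disk.

The next corollary is a non-orientable counterpart of Gabai's higher genus version of Dehn's lemma \cite{Gab}.

\begin{corollary}
Let $M$ be a compact connected oriented $3$-manifold and $\gamma\subset\partial M$ a simple closed curve. Suppose that $\gamma\times\{1/2\}$ bounds a compact, connected, twisted orientable surface $S$, properly and smoothly embedded in $M\times I$. Then $\gamma$ bounds a connected surface $R$ embedded in $M$ with $\chi(R)\geq\chi(S)$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to the double of $S$. We may assume that its projection is embedded near $\partial M$, so that $N$ misses $\partial M$. The resulting connected surface meets $\partial M$ transversely in $\gamma$. Its two halves are connected and have total Euler characteristic $2\chi(S)$. We take the half with the larger Euler characteristic.
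\end{proof}

We finish with a monotonicity property of $h_Y$.

\begin{corollary}\label{cor:mono}
Let $Y'\subset Y\times I$ be a closed, connected, smoothly embedded $3$-manifold that separates the two ends, and let $p\colon Y'\to Y$ be the projection. If $\alpha$ is Poincar\'e dual to $b\in H^1(Y;\Z/2)$ and $\alpha'$ is Poincar\'e dual to $p^*b$, then $h_Y(\alpha)\leq h_{Y'}(\alpha')$.
\end{corollary}
\begin{proof}
A connected surface embedded in $Y'$ in the class $\alpha'$ is $b$-orientable. Since $p$ has degree $\pm1$, it represents $\alpha$ in $Y\times I$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{example}
Corollary~\ref{cor:mono} fails for general maps of degree $\pm1$. The lens spaces $L(16,7)$ and $L(16,1)$ are homotopy equivalent, since $7\equiv-3^2 \pmod{16}$. By \cite{BW}, the non-zero class has Euler genus $2$ in the first and $8$ in the second.
\end{example}

\end{document}
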